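# Finite-time collision and pinch-off of smooth generalized SQG patches in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently small $\alpha>0$ we construct two disjoint bounded patches with $C^\infty$ boundaries that collide in finite time under the unforced generalized SQG equation on $\mathbb R^2$. We also construct a single smooth, simply connected patch that pinches off. In both cases the curvature blows up, at a rate that can be prescribed.

## 1. Introduction

We study

$$\theta_t+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(K*\theta),\qquad K(x)=\tfrac{1-\alpha}{2}|x|^{-\alpha},\qquad 0<\alpha<1. \tag{1}$$

After rescaling time, $u=\nabla^\perp(-\Delta)^{-1+\alpha/2}\theta$. This family interpolates between 2D Euler ($\alpha=0$) and SQG ($\alpha=1$). A patch, or sharp front, is a solution $\theta=\mathbf 1_{\Omega(t)}$. Smooth Euler patches stay smooth for all time. For $0<\alpha<1$, disjoint patches bounded by simple $H^3$ curves have a unique local evolution [G, KYZ].

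Córdoba, Fontelos, Mancho and Rodrigo [CFMR] found numerically that two patches can collide at a point while their curvature blows up. Whether bounded, smooth, non-touching patches in the plane can become singular has remained open for every $\alpha>0$. The best previous results are the following.

* Gancedo and Strain [GS] proved that two branches of an SQG front cannot collide while the curvature stays bounded. Kiselev–Luo [KL] and Jeon–Zlatoš [JZ1] refined and extended this criterion.
* Kiselev, Ryzhik, Yao and Zlatoš [KRYZ] proved blow-up for small $\alpha$ on the half-plane, for patches touching the wall. Gancedo and Patel [GP] reached $\alpha<1/3$.
* Jeon and Zlatoš [JZ2] proved blow-up in the plane for $\alpha\le1/3$, for patches that already touch at the initial time.
* Gómez-Serrano and Pasquariello [GSP] constructed, for $7/4<\alpha<2$, self-similar unbounded fronts that form a corner.

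We prove that such singularities occur for small $\alpha$. Call a smooth function $d:(0,3]\to(0,\infty)$ *admissible* if $d(s)\to0$ as $s\to0$ and $|d^{(j)}|\le C_{j,\kappa}\,d^{1-\kappa}$ for all $j\geq1$ and $\kappa>0$. Examples are $e^{-\log^2 s}$, $e^{-1/s}$ and $\exp(-e^{1/s})$.

**Theorem.** *There is $\alpha_0>0$ with the following property. Let $0<\alpha<\alpha_0$ and let $d$ be admissible. Then (1) has solutions $\mathbf 1_{\Omega(t)}$, $-\frac12\le t<0$, with $\Omega(t)=-\Omega(t)$ bounded and $\partial\Omega(t)$ embedded and $C^\infty$, of each of two types.*

* ***Collision:*** *$\Omega(t)$ consists of two Jordan domains with disjoint closures.*
* ***Pinch-off:*** *$\Omega(t)$ is one Jordan domain.*

*In both cases, for some constant $C$,*

$$C^{-1}d(|t|)\le \operatorname{dist}(0,\partial\Omega(t))\le C\,d(|t|),\qquad \frac{C^{-1}}{d(|t|)}\le\max_{\partial\Omega(t)}|\text{curvature}|\le \frac{C}{d(|t|)}.$$

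*At $t=0$ two boundary arcs meet at the origin, and neither is $C^1$ there. Near the origin their four halves lie within angle $O(\alpha^{1/8})$ of the four half-axes.*

Thus the unique smooth solution with datum $\mathbf 1_{\Omega(-1/2)}$ blows up in finite time. In particular, for small $\alpha$, the regularity hypothesis in the no-splash theorems cannot be removed. We do not treat SQG itself, we do not compute $\alpha_0$, and we make no stability claim.

**Idea of the proof.** The union of the first and third quadrants is a steady patch, the analogue of the Bahouri–Chemin cross [BC]. Its boundary particles reach the corner in finite time. We round the corner at a prescribed radius $r(t)$, which changes slowly compared with the time a particle needs to pass it.

The forward evolution is very unstable on the incoming edge, and the backward evolution is very unstable on the outgoing edge. We therefore prescribe each particle's position *at the moment it passes the corner*, and solve forward and backward from there. This problem is stable. One vector field is both an exact symmetry and tangent to the data curve, and commuting with it gives $C^\infty$ regularity.

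The centrally symmetric geometry is that of [CFMR] and of Denisov's Euler example with an external strain [D]. The dominance of the far-field strain goes back to [KS, KRYZ]; see also [E]. Section 6 rules out spiralling of the cross, an issue familiar from the elliptic problem in [ASW].

**Conventions.** We first fix $\alpha$ small, then a parameter $\delta$ small, and finally let a parameter $\nu$ tend to $0$.

* Constants in $\lesssim$, $\approx$, $O(\cdot)$ depend at most on the number of derivatives taken.
* Constants $C_*$ may depend on $\alpha$, $d$ and indices such as $j,\kappa$. They never depend on $\delta$, $\nu$, or the parameters $\varepsilon,\lambda$ below.
* $o(1)$ tends to $0$ as $\delta\to0$, uniformly in $\nu$ and $\lambda$. We absorb $o(1)$ into $O(\alpha)$ when convenient.

## 2. The approximate solution

Identify $\mathbb R^2$ with $\mathbb C$. We consider curves $X:\mathbb R\to\mathbb C\setminus\{0\}$ with $X(a+\ell)=X(a)$ (collision) or $X(a+\ell)=-X(a)$ (pinch-off). Put $\mathbb T=\mathbb R/\ell\mathbb Z$. The patch bounded by $\pm X$ has velocity

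$$u_X(x)=-\int_{\mathbb T}\big[K(x-X(b))-K(x+X(b))\big]X_b(b)\,db.$$

Its strength is $1$ for counterclockwise orientation and $-1$ for clockwise orientation. We must solve $X_t=u_X(X)$. In terms of $w=\log X$ this is

$$w_t=U[w]:=u_X(X)/X.$$

Let $v=\nabla^\perp(x_1x_2|x|^{-\alpha})$ and $\beta=2-\alpha$. For $x=e^w$ with argument $\vartheta$,

$$V(w):=v(x)/x=|x|^{-\alpha}\big(-\cos2\vartheta+\tfrac{i\beta}{2}\sin2\vartheta\big).$$

For $x>0$ we have $\int_0^\infty[K(x-s)-K(x+s)]\,ds=x^{1-\alpha}$. Hence, **if $X$ is the boundary of the first quadrant, then $u_X=v$ on both half-axes.**

### The reference curve

For $0<\delta,\nu<1$ and $|a|<3$, set

$$r(a)=\delta\,(d(|a|)+\nu)\,e^{-1/(9-a^2)},$$

and set $r=0$ elsewhere. This function is smooth, and

$$|\partial_a^j\log r|\le C_*(\delta/r)^\kappa\qquad(j\ge1,\ \kappa>0). \tag{2}$$

For $|a|<3$ and $t\in I=[-1,1]$, let $X^0(a,t)$ be the trajectory of $v$ that passes through $r(a)e^{i\pi/4}$ at time $a$. Explicitly,

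$$X^0=r(a)\Gamma(\xi),\qquad t-a=r(a)^\alpha J(\xi),$$

$$\Gamma(\xi)=(\cosh\beta\xi)^{1/\beta}e^{i\arctan e^{\beta\xi}},\qquad J(\xi)=\int_0^\xi|\Gamma|^\alpha .$$

At $t=0$ the ends $a=3$ and $a=-3$ lie on the positive real and imaginary axes. Put $L=1/\delta$. Continue the curve along the real axis to $L$, then along $L\mathcal C$, and then inward along the imaginary axis. Here $\mathcal C\subset\{1\le|x|\le3\}$ is a fixed simple arc that continues the axes smoothly. For collision it joins $1$ to $i$ through the first quadrant. For pinch-off it joins $1$ to $-i$ through the fourth.

Parametrize the added part by $|\partial_a\log X^0|=1/(\alpha m(a))$. Here $m$ is a fixed smooth function with values in $[3,4]$, equal to $|a|$ near $|a|=3$ and to $4$ for $|a|\ge4$. Transport this part by $v$ for $t\in I$, and put $|\xi|=\infty$ on it. Let $\mathcal A\subset\mathbb T$ be the set of labels of $L\mathcal C$.

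We write

$$w^0=\log X^0,\quad \rho=|X^0|,\quad \rho_-=\min(\rho,1),\quad h=|w^0_a|^{-1},\quad Z=h\partial_a,$$

$$E=r(a)/\rho\approx e^{-|\xi|},\qquad E_0=r(t)/\rho .$$

At a fixed time, let $d\sigma=da/h$ with $\sigma=0$ at $a=t$, so that $Z=\partial_\sigma$. A prime denotes evaluation at a second label $b$, and $\Delta$ is the $\sigma$-distance from $a$ to $b$ in $\mathbb T$.

### The data curve and its symmetries

Define $\tau:\mathbb T\to I$ by $\tau(a)=a$ for $|a|\le1$, and by $\tau=\pm1$ between $a=\pm1$ and $\mathcal A$. On $\mathcal A$ let $\tau$ be a fixed smooth function of position on $\mathcal C$, constant near the ends, with $\tau_a<0$ where $|\tau|<1$. Put

$$Y_0=\partial_\lambda,\qquad Y_1=\partial_t+n_1(a)\partial_a,\qquad Y_2=n_2(a)\partial_a,$$

where $\lambda$ is a homotopy parameter introduced in Section 4. Choose smooth $n_1,n_2$, with bounds independent of $\delta$, such that

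* $n_1^2+n_2^2\geq 1/C_*$;
* $(n_1,n_2)=(1,0)$ off $\mathcal A$;
* $n_1\tau_a=1$ and $n_2=0$ wherever $|\tau|\le\frac34$.

The three fields are then tangent to the curve $t=\tau(a)$ where $|t|\le\frac34$. The symbol $Y^j$ denotes any word of length $j$ in them.

**Lemma 1.** *$X^0$ is smooth and has the following properties.*

*(a) $h\approx\min(\rho^\alpha,\alpha)$, and $h=(1+O(\alpha))\rho^\alpha$ for $|a|\le3$. For $1\le i\le3$, $|Z^iw^0|+|Z^i\log h|\lesssim1$. Off $\mathcal A$, $|\partial_t\log h|\lesssim\alpha\rho^{-\alpha}$. On $\mathcal A$, $\partial_t\log h=o(1)$.*

*(b) $|Y^jw^0|+|ZY^jw^0|\le C_*\rho_-^{-\kappa}$ for all $j\ge1$ and $\kappa>0$.*

*(c) The core $\{\rho\le10r(t)\}$ is an arc on which $X^0/r(t)$ is $o(1)$-close to $\Gamma$ in $C^2$. The rest of $\mathbb T\setminus\mathcal A$ consists of two edges. On them $|Z\log\rho|=1+O(E_0^2)+o(1)\geq\frac12$, and the angle to the nearby half-axis is $O(E)$, as is its $Z$-derivative.*

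*(d) For $|a|\le3$, $E\le2E_0+o(1)\rho$ and $E_0\le2E+o(1)\rho$.*

*Proof.* Let $|a|<3$. Then $\rho^\alpha=r^\alpha J_\xi\approx r^\alpha+\alpha|t-a|$ and $\partial_t=\rho^{-\alpha}\partial_\xi$. Also

$$Y_1\xi=-\frac{r_a}{r}\frac{\alpha J}{J_\xi},\qquad Y_1w^0=\frac{r_a}{r}\Big(1-\frac{\alpha J}{J_\xi}\frac{\Gamma_\xi}{\Gamma}\Big),\qquad \frac{\Gamma_\xi}{\Gamma}=\tanh\beta\xi+\frac{i\beta}{2}\operatorname{sech}\beta\xi .$$

As $\xi\to\pm\infty$, the function $\alpha J/J_\xi\mp1$ and all its derivatives are bounded by $C_*e^{-\alpha|\xi|}$.

Consider finite sums of products of a polynomial in the derivatives of $\log r$ and a function of $\xi$ that is bounded, with all derivatives, by $C_*e^{-\alpha|\xi|}$. This class contains $Y_1w^0$ and $Y_1(\Gamma_\xi/\Gamma)$, and it is preserved by $Y_1$ and $\partial_\xi$. By (2), its members are bounded by

$$C_*(\delta/r)^\kappa(r/\rho)^\alpha\le C_*(\delta/\rho)^\kappa\qquad(0<\kappa\le\alpha).$$

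Since $\rho^\alpha\partial_a=\rho^\alpha Y_1-\partial_\xi$, this gives (b). With $\kappa<\alpha$ it also shows that $X^0$ joins the straight parts smoothly at $|a|=3$. With $\kappa=\alpha$ it gives

$$(\rho^\alpha\partial_a)^iw^0=(-\partial_\xi)^i\log\Gamma+o(1)\qquad(i\ge1),$$

and this remains true after applying $\partial_\xi$. Moreover $\rho^\alpha\xi_a=-1+o(1)e^{\alpha|\xi|}$. Finally, $|\Gamma_\xi/\Gamma|-1$ and its derivative are $O(\alpha)$. These facts give (a) and the angle bound.

By (2), $r^{\alpha/2}$ and $r^\alpha$ have Lipschitz constant $o(1)$. Also $|t-a|\lesssim\rho^\alpha/\alpha$. Hence $|r(a)^{\alpha/2}-r(t)^{\alpha/2}|\le o(1)\rho^\alpha$, which gives (d). Likewise $|r(a)^\alpha-r(t)^\alpha|\le o(1)\rho^\alpha$, which gives the rest of (c).

On the straight parts, $\rho(a,t)^\alpha=\rho(a,0)^\alpha\mp\alpha t$ and $h=\alpha m\,\rho(a,t)^\alpha/\rho(a,0)^\alpha$. On $\mathcal A$, the flow of $V$ is $O(L^{-\alpha})$-close to the identity in every $C^k$. The claims follow there directly. ∎

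In particular, the $\sigma$-measure of $\{\rho_1<\rho<\rho_2\}$ is at most

$$(2+o(1))\log(\rho_2/\rho_1)+O(1). \tag{3}$$

## 3. The contour operator

From now on $K$ in $u_X$ and $U$ is replaced by $\frac{1-\alpha}2(|x|^2+\varepsilon^2)^{-\alpha/2}$. We take $0<\varepsilon\le\alpha\nu\min_I r$, so small that this changes $U[w^0]$ by at most $\delta$. The bounds $|\nabla^jK|\lesssim\alpha|x|^{-\alpha-j}$, $j\ge1$, hold uniformly in $\varepsilon$.

We consider $w=w^0+\zeta$ and $X=e^w$, with $\zeta$ periodic and

$$|\zeta|+|Z\zeta|+|Z^2\zeta|\le\alpha^{1/8}. \tag{4}$$

By Lemma 1, using the lift of $b$ nearest to $a$ in $\sigma$,

$$|X-X'|\gtrsim\min(\Delta,1)\max(\rho,\rho'),\qquad |X+X'|\gtrsim\max(\rho,\rho'). \tag{5}$$

Define

$$\mathcal Mf=|f|+\int\Big(\Delta^{-1/2}\mathbf 1_{\Delta\le1}+\frac{\rho'}{\rho}\mathbf 1_{\rho'\le\rho}+\alpha\Big(\frac{\rho}{\rho'}\Big)^{\alpha}\mathbf 1_{\rho'>\rho}\Big)|f'|\,d\sigma' .$$

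Call a weight $W(\rho)$ *moderate* if $W$ is nondecreasing and $\rho^{-1/2}W$ is nonincreasing. By (3) and Schur's test, $\|W\mathcal Mf\|_{L^p(d\sigma)}\lesssim\|Wf\|_{L^p(d\sigma)}$ for moderate $W$ and $1\le p\le\infty$.

**Lemma 2.** *Assume (4). Let $k\ge1$ and $|f_l|+|Zf_l|\le\omega_l(\rho)$ for $2\le l\le k$. Suppose each $\omega_l$ is nonincreasing and $\rho\,\omega$ is nondecreasing, where $\omega=\prod\omega_l$. Then at each point, for every $0<\eta\le1$,*

$$|D^kU[w](f_1,\dots,f_k)|\lesssim\rho^{-\alpha}\omega\,\big(\eta^{1/4}\mathcal MZf_1+\eta^{-1}\mathcal Mf_1\big).$$

*Also $|U[w]|+|ZU[w]|\lesssim\rho^{-\alpha}$. The same bounds hold for $V$.*

*Proof.* Write $U=\int H(w,w')\,Zw'\,d\sigma'$, where

$$H=-\frac{X'}X\big[K(X-X')-K(X+X')\big].$$

For $\Delta\ge1$, the mean value theorem and (5) bound $H$ and each of its derivatives in $(w,w')$ by a constant times

$$\alpha\rho^{-\alpha}(\rho'/\rho)^2\quad(\rho'\le\rho),\qquad\qquad \alpha\rho'^{-\alpha}\quad(\rho'>\rho). \tag{6}$$

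For $\Delta\le1$, a derivative of $H$ of order $j$ is $O(\rho^{-\alpha}\Delta^{-\alpha-j})$. Further derivatives in diagonal directions $(f,f)$ do not change this bound.

The form $D^kU$ is the integral of $D^kH[(f_1,f_1'),\dots,(f_k,f_k')]\,Zw'$, plus $k$ terms of the form $D^{k-1}H[\dots]\,Zf_l'$. Near the diagonal, write $(f,f')=(f,f)+(0,f'-f)$. Each argument of $H$ then costs a factor $|f|+|f'-f|/\Delta$.

Split the integral smoothly into the regions $\Delta\le\eta$ and $\Delta\ge\eta/2$. In the first region, bound $|f_1'-f_1|$ by the integral of $|Zf_1|$ and use

$$x^{-\alpha}+\int_x^\eta s^{-1-\alpha}ds\lesssim\eta^{1/4}x^{-1/2}\qquad(0<x\le\eta).$$

In the second region, use $|f_1'-f_1|/\Delta\lesssim(|f_1|+|f_1'|)/\eta$, and integrate the term containing $Zf_1'$ by parts. For $\rho'\le\rho$, one power of $\rho'/\rho$ in (6) absorbs $\omega'/\omega$. This proves the main bound.

The kernel bounds give $|U|\lesssim\rho^{-\alpha}$. Since $U$ commutes with reparametrizations, $ZU[w]=h\,DU[w](h^{-1}Zw)$, which is $O(\rho^{-\alpha})$. The claims for the local map $V$ are immediate. ∎

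For $\alpha/8\le\gamma\le\alpha/4$ define

$$\varpi=\rho_-^\gamma\max(\rho,1)^{\alpha/4},\qquad W_\gamma=\varpi\,(1+\rho^\alpha)^{1/2},\qquad \|f\|_\gamma^2=\int_I\int_{\mathbb T} W_\gamma^2|f|^2\,d\sigma\,dt .$$

The weight $W_\gamma$ is moderate. Since $w^0_t=V(w^0)$, the error of the reference curve is

$$R=U[w^0]-V(w^0).$$

**Lemma 3.** *We have*

$$h(|R|+|ZR|)\lesssim\alpha^{1/4}E^{1/4}+o(1)h^{1/2}. \tag{7}$$

*For all $j\geq0$ and $\kappa>0$, $|Y^jR|\le C_*\rho^{-\alpha}\rho_-^{-\kappa}$. For each $k$, the quantity*

$$\mathcal E_k=\sum_{j\le2k+1}\Big(\|hY^jR\|_{\alpha/8}+\sup\rho_-^{\alpha/8}h|Y^jR|\Big)$$

*is at most $C_*$ and is $o(1)$.*

*Proof.* We first show

$$|R|\lesssim\rho^{-\alpha}\min(\alpha,E_0)+o(1). \tag{8}$$

For this we may take $\varepsilon=0$. By Lemma 2 we may assume $\rho\le L/10$.

The region $\rho'\le4\rho$ and the core contribute $O(\alpha\rho^{-\alpha})$ to $U[w^0]$, because the bracket in $H$ is $O(\alpha\rho^{-\alpha}(1+\Delta^{-1/2}))$ there. The arc $\mathcal A$ contributes $o(1)$. For $\rho'>4\rho$, Taylor expansion gives

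$$H=-\tfrac{\alpha(1-\alpha)}2\rho'^{-\alpha}\big(1+e^{2i(\vartheta'-\vartheta)}+O(\rho^2/\rho'^2)\big).$$

The two edges have opposite radial orientations, and $\vartheta'$ equals $0$ or $\pi/2$ up to $O(E')$. Integrating over them gives

$$U[w^0]=-\rho^{-\alpha}\big(e^{-2i\vartheta}+O(\alpha)\big)+o(1).$$

This proves the bound with $\alpha$ in (8).

For the bound with $E_0$ we may assume $E_0$ is small. Compare with the exact quadrant, for which $U=V$. From both curves discard the parts with $\rho'\lesssim r(t)$ or $\rho'\ge L/2$. By (6) this costs $O(\rho^{-\alpha}E_0^2)+o(1)$. Rotate each remaining point onto its half-axis. By Lemma 1(c,d) and the kernel bounds in the proof of Lemma 2, this changes $U$ and $V$ by $O(\rho^{-\alpha}E_0)+o(1)$. So (8) holds.

Lemma 2 and the identity $\partial_a^2U=D^2U(w_a,w_a)+DU\,w_{aa}$ give $|Z^2R|\lesssim\rho^{-\alpha}$. Interpolating with (8) on unit $\sigma$-intervals and using Lemma 1(d) gives (7).

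Each $Y_i$ generates a symmetry of $U$, so the ordinary chain rule holds for $Y^j(U[w])$. The pointwise bound on $Y^jR$ therefore follows from Lemmas 1(b) and 2. It gives $\mathcal E_k\le C_*$. It also shows that the regions $\rho<1/N$ and $\rho>N$ contribute arbitrarily little to $\mathcal E_k$ for large $N$, uniformly in $\delta,\nu$. On compact ranges of $\rho$, (8) gives $R=o(1)$. Interpolation along the lines $a-t=\text{const}$ then gives $Y^jR=o(1)$ there. ∎

## 4. The corrected problem and its linearization

Fix $\chi\in C_c^\infty((-\frac34,\frac34))$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Put $\mathcal U=\chi(t)U+(1-\chi(t))V$. For $0\le\lambda\le1$ consider

$$w_t=\mathcal U[w]-(1-\lambda^4)\chi R\quad\text{on }\mathbb T\times I,\qquad w=w^0\ \text{ on }t=\tau(a). \tag{9}$$

At $\lambda=0$ this is solved by $w^0$. At $\lambda=1$ and $|t|\le\frac12$ it is the mollified patch equation. Equivalently,

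$$\zeta_t=\mathcal U[w]-\mathcal U[w^0]+\lambda^4\chi R.$$

In Sections 4–6, $w$ is a smooth solution of (9) satisfying (4), and $f$ is a smooth solution of

$$f_t=D\mathcal U[w]f+F,\qquad f=0\ \text{ on }t=\tau(a). \tag{10}$$

Write $f=(P-iQ)w_a$ with $P,Q$ real, and put $\Xi=Xf$. With $x\wedge y=x_1y_2-x_2y_1$, set

$$q=\Xi\wedge X_a=Q|X_a|^2,\qquad y=hq/\rho^2,\qquad p=P/h .$$

Thus $y$ and $p$ are the scaled normal and tangential displacements, and $|f|\approx|y|+|p|$. Let

$$G(x,x')=K(x-x')+K(x+x'),\qquad \tilde F=|F|+(|R|+|ZR|)|f|.$$

We claim that

$$q_t=-\chi\,\partial_a\!\int G(X,X')\,q'\,db+(XF)\wedge X_a+O\big(h^{-1}\rho^2(|R|+|ZR|)|f|\big), \tag{11}$$

$$|P_t|\lesssim h\,(\rho^{-\alpha}\mathcal My+\tilde F). \tag{12}$$

Use the identity $(k\cdot\Xi)T-(k\cdot T)\Xi=(\Xi\wedge T)k^\perp$ and integrate by parts. This shows that the variation of the field $u_X$ at a fixed point $x$ is $\nabla^\perp\int G(x,X')q'\,db$. The equations for $\Xi$ and $X_a$ both contain the gradient of $\chi u_X+(1-\chi)v$. This matrix is trace-free, so it drops out of $(\Xi\wedge X_a)_t$. The forcing in (9) produces the error term. This proves (11).

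Reparametrization invariance gives $D\mathcal U(Pw_a)=P\,\partial_a\mathcal U$. Hence

$$(P_t-iQ_t)w_a=D\mathcal U(-iQw_a)+iQ\,\partial_a\mathcal U+O(\tilde F).$$

The middle term is $O(\rho^{-\alpha}|y|)$ by Lemma 2. For any displacement $\Xi$, the full variation of $u_X(X)$ is

$$\sum_\pm\int\nabla^\perp K(X\pm X')\,\big((\Xi'\pm\Xi)\wedge X_b'\big)\,db .$$

Its component along $X_a$ is $O(\rho^{1-\alpha}\mathcal M(\Xi/X))$. Near the diagonal this holds because $(X-X')\wedge ZX=O(\rho^2\Delta^2)$. For $\rho'\gg\rho$ it holds because $\nabla K(X-X')+\nabla K(X+X')=O(\alpha\rho\rho'^{-2-\alpha})$. The remaining terms are bounded directly. Applying this to the displacement $-iQX_a$ gives (12).

## 5. A weighted energy estimate

**Proposition 4.** *For $\alpha/8\le\gamma\le\alpha/4$, $\|f\|_\gamma\le C_*\|hF\|_\gamma$.*

*Proof.* Let $\varsigma=\operatorname{sgn}(t-\tau(a))$ and $\mu=\rho^\alpha\varpi^2\Theta$, where

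$$\Theta=1+\tfrac1{200}\big[(1-|\xi|^{1/2})_++2-|t-\tau|^{1/2}\big]\in[1,\,1.015].$$

The function $\Theta$ is uniformly $\frac12$-Hölder in $\sigma$. Define the damping

$$\mathcal D=-\varsigma\,\partial_t\log(\mu h\rho^{-4}).$$

Off $\mathcal A$ we have $\varsigma\,\partial_t\log\rho=\rho^{-\alpha}\tanh\beta|\xi|$. On $\mathcal A$ we have $\rho^{-\alpha}=o(1)$. So Lemma 1(a) gives

$$\mathcal D\gtrsim1+\rho^{-\alpha}+\rho^{-\alpha}|\xi|^{-1/2}+|t-\tau|^{-1/2},\qquad \mathcal D\ge3.9\,\rho^{-\alpha}\ \text{ if }|\xi|\ge2. \tag{13}$$

Since $y=0$ at $t=\tau(a)$, we have $\int_I\varsigma\,\partial_t(\mu y^2/h)\,dt\ge0$ for each $a$. With (11), this yields

$$\iint\mu\mathcal Dy^2\,d\sigma dt\le\int_I|\mathcal B|\,dt+O\Big(\iint\mu|y|\tilde F\,d\sigma dt\Big), \tag{14}$$

where

$$\mathcal B=2\iint\varsigma\mu\,\frac{\rho'^2}{\rho^2}\,ZG(X,X')\,yy'\,d\sigma d\sigma'$$

and $Z$ acts on the first variable. Fix $t\in(-1,1)$ and put $\mathcal N=\int\mu\mathcal Dy^2d\sigma$. We show that $|\mathcal B|\le0.97\,\mathcal N$.

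*The singular part.* For $\Delta\le1$ let $k(\sigma,\sigma')=\nabla K(X-X')\cdot ZX$. By (4),

$$|k|\lesssim\alpha\rho^{-\alpha}\Delta^{-1-\alpha},\qquad |k(\sigma,\sigma')+k(\sigma',\sigma)|\lesssim\alpha\rho^{-\alpha}\Delta^{-\alpha}.$$

Symmetrize the contribution of $k$ to $\mathcal B$. If $\varsigma=\varsigma'$, the symmetrized kernel is $O(\alpha\mu\rho^{-\alpha}\Delta^{-1/2-\alpha})$.

If $\varsigma\ne\varsigma'$, a point with $\tau=t$ lies between the two labels. Either it is $a=t$, and then $|\xi|,|\xi'|\lesssim\Delta$. Or it lies in $\mathcal A$, and then $|t-\tau|,|t-\tau'|\lesssim\Delta$. In both cases (13) gives $\rho^{-\alpha}\Delta^{-1/2}\lesssim(\mathcal D\mathcal D')^{1/2}$.

So the symmetrized kernel is always $O(\alpha\Delta^{-1/2-\alpha}(\mu\mathcal D\mu'\mathcal D')^{1/2})$. It contributes $O(\alpha)\mathcal N$.

*The remaining part.* For $|x'|\ge3|x|$,

$$G(x,x')=2K(x')+\nabla^2K(x')[x,x]+O(\alpha|x|^4|x'|^{-4-\alpha}), \tag{15}$$

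with the corresponding expansion for $\nabla_xG$. Moreover $\|\nabla^2K(x')\|\le\frac\alpha2|x'|^{-2-\alpha}$. After removing $k$, the kernel $\rho^{-2}\rho'^2ZG$ is therefore bounded in absolute value by

$$(1+O(\alpha^{1/8}))\,\alpha\rho'^{-\alpha}\mathbf 1_{\rho'>\rho}+O\big(\alpha\rho^{-\alpha}\min(\rho/\rho',\rho'/\rho)\big).$$

The second term contributes $O(\alpha)\mathcal N$. The first contributes at most

$$2.03\,(1+O(\alpha^{1/8}))\iint_{\rho'>\rho}\alpha(\rho/\rho')^{9\alpha/8}\,|\varpi y|\,|\varpi'y'|\,d\sigma d\sigma' .$$

By (3) and Schur's test, the kernel in this integral has $L^2$ operator norm at most $\frac{16}9+O(\alpha)$. The set $\{|\xi|\le2\}$ has measure $O(1)$. Restricting either variable to it gives Hilbert–Schmidt norm $O(\alpha^{1/2})$. Since $2.03\cdot\frac{16}{9}<3.7$, (13) gives

$$|\mathcal B|\le\big(\tfrac{3.7}{3.9}+O(\alpha^{1/8})\big)\mathcal N\le0.97\,\mathcal N .$$

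Now (13), (14) and Cauchy–Schwarz give

$$\|y\|_\gamma\lesssim S:=\|\rho_-^\alpha\tilde F\|_\gamma.$$

*The tangential part.* For $|a|<3$ we have $d\sigma\,dt\approx da\,d\xi$, $\rho\approx r(a)e^{|\xi|}$ and $W_\gamma\approx\rho^\gamma$. Integrate (12) at fixed $a$, starting from $t=\tau(a)$, where $|\xi|$ is smallest. This bounds $W_\gamma|p|$ by the convolution in $|\xi|$ of $W_\gamma(\mathcal My+\rho^\alpha\tilde F)$ with $e^{-(\alpha-\gamma)s}\mathbf 1_{s>0}$. For $E^{1/4}W_\gamma|p|$ the kernel improves to $e^{-s/4}\mathbf 1_{s>0}$.

For the other labels, $h$ and $W_\gamma$ vary in time by at most a factor $C_*$, and we integrate (12) directly. Altogether,

$$\|E^{1/4}f\|_\gamma\lesssim S,\qquad \|f\|_\gamma\le C_*S .$$

By (7), $S\le C_*\|hF\|_\gamma+(O(\alpha^{1/4})+o(1))S$. This finishes the proof. ∎

## 6. An estimate without loss at small scales

Proposition 4 allows $f$ to grow like a negative power of $\rho$. We now remove this loss using rotation invariance. At a fixed time, let $\mathcal J=\{a:\rho\le\rho_*\}$ and

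$$|g|_\kappa=\|\rho^\kappa g\|_{L^1(\mathcal J,d\sigma)}+\|\rho^\kappa g\|_{L^\infty(\mathcal J)} .$$

**Proposition 5.** *Assume also that $|Y_1\zeta|+|ZY_1\zeta|\le\rho_-^{-\alpha/8}$. There is $\rho_*>0$, depending only on $\alpha$ and $d$, such that at each time and for $0\le\kappa\le\alpha/2$,*

$$\sup\rho_-^\kappa|f|\lesssim|hF|_\kappa+C_*N,\qquad N:=\sup\rho_-^{\alpha/2}(|f|+|Y_1f|).$$

*Proof.* Choose $\rho_*$ so that $\mathcal J\subset(-3,3)$ and $\big|h(|Y_1w|+|ZY_1w|)\big|_0\le1$. This is possible because that function is at most $C_*\rho^{7\alpha/8}$. Off $\mathcal J$ we have $|f|\le C_*N$, so we work on $\mathcal J$. Put

$$g_0=h\big(|Y_1f|+(|Y_1w|+|ZY_1w|+|R|+|ZR|)|f|\big),\qquad g=g_0+h|F| .$$

By (7),

$$|g|_\kappa\lesssim|hF|_\kappa+C_*N+\alpha^{1/4}\sup\rho_-^\kappa|f|.$$

So it suffices to prove $\rho^\kappa|f|\lesssim|g|_\kappa+C_*N$ on $\mathcal J$.

*Step 1: an integral equation.* On $\mathcal J$ we have $q_a=Y_1q-q_t$, and $q=|X|^2f\wedge w_a$. Insert (11) and integrate from $\sigma=0$, where $q=0$. This gives

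$$y=\chi Ty-\frac h{\rho^2}\int_0^\sigma (XF)\wedge ZX\,d\sigma'+O\Big(\Big|\int_0^\sigma\frac{\rho'}\rho\, g_0'\,d\sigma'\Big|\Big). \tag{16}$$

Here $T$ has kernel $h\rho^{-2}\rho'^2[G(X,X')-G(X_c,X')]$ with respect to $d\sigma'$, and $X_c=X|_{\sigma=0}$.

Let $s=-Z|X|^2/(2\rho^2)$. This is the value of $y$ for the rotation $f=i$. It satisfies $s=-\operatorname{sgn}\sigma+O(\alpha^{1/8}+E_0)$, and $|s|\approx1$ on the edges. For $\rho\ge10r(t)$ define

$$A\psi(\rho)=\frac\alpha2\sum_{\text{edges}}\int_{\rho'>\rho}\Big(\frac\rho{\rho'}\Big)^\alpha \psi'\,\frac{d\rho'}{\rho'},$$

and extend $A\psi$ continuously as a constant on the core.

The Hessian term in (15) equals $\frac\alpha2|x|^2|x'|^{-2-\alpha}(\cos2(\vartheta-\vartheta')+O(\alpha))$. Use this for $\rho'\ge4\rho$. For $\rho'\le4\rho$ use (5) and

$$|K(x)-K(\tilde x)|\le\alpha\,\big|\log|x/\tilde x|\big|\max(K(x),K(\tilde x)).$$

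We find that $T\psi=sA(\psi/s)+T_1\psi$ for $\psi$ vanishing on $\mathcal A$, where

$$|T_1(\sigma,\sigma')|\lesssim\alpha(\alpha^{1/8}+E_0)\Big(\frac\rho{\rho'}\Big)^\alpha\mathbf 1_{\rho'>\rho}+\alpha\min\Big(\frac\rho{\rho'},\frac{\rho'}\rho\Big)\big(1+\Delta^{-1/2}+|\sigma'|^{-1/2}\big). \tag{17}$$

We set $T_1=0$ for $b\in\mathcal A$. Note that $\int_{\mathcal A}|T|\,d\sigma'\lesssim(\rho/L)^\alpha$ and $A1=1+O((\rho/L)^\alpha)$.

*Step 2: testing with a rotation.* Rotation invariance gives $DU[w]\,i=0$. So the constant $f=i$ solves the differential equation in (10) with

$$F=-(1-\chi)|X|^{-\alpha}(2\sin2\vartheta+i\beta\cos2\vartheta).$$

For this $F$,

$$(XF)\wedge ZX=2(1-\chi)\rho^{2-\alpha}\big(1+O(\alpha^{1/8}+E_0)\big).$$

Hence the second term in (16) equals $(1-\chi)(s+O(\alpha^{1/8}+E_0))$. The nonzero value of $q$ at $\sigma=0$ adds $O(E_0)$. The last term in (16) has bounded $|\cdot|_0$-norm, by (7) and the choice of $\rho_*$. The leading terms $s=\chi s+(1-\chi)s$ cancel, and we obtain

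$$|\chi T_1s|\lesssim(1-\chi)\alpha^{1/8}+g_1,\qquad\text{for some $g_1$ with } |g_1|_0\lesssim1. \tag{18}$$

*Step 3: the normal part.* Return to the given $f$. Put

$$\tilde y=y\mathbf 1_{\mathcal J},\qquad \phi=A(\tilde y/s),\qquad z=\tilde y-\chi s\phi.$$

All three vanish off $\mathcal J$. On the edges,

$$\rho\phi_\rho=\alpha(1-\chi)\phi-\frac\alpha2\sum_{\text{edges}}\frac zs,\qquad \phi(\rho_*)=0 .$$

Solving this ODE gives

$$\sup\rho^\kappa|\phi|+|\rho\phi_\rho|_\kappa\lesssim\alpha|z|_\kappa,\qquad (1-\chi)|\phi|_\kappa\lesssim|z|_\kappa. \tag{19}$$

On $\mathcal J$ we have $|T(y-\tilde y)|\le C_*N\rho^\alpha$. So (16) gives $|z-\chi T_1\tilde y|_\kappa\lesssim|g|_\kappa+C_*N$. Decompose

$$T_1\tilde y=T_1z+\chi\int T_1(\sigma,\sigma')\,s'(\phi'-\phi)\,d\sigma'+\phi\,\chi T_1s .$$

Each of the three terms has $|\cdot|_\kappa$-norm $O(\alpha^{1/8})|z|_\kappa$.

* For the first, this follows from (17).
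* For the second, write $\phi'-\phi$ as the integral of $\rho\phi_\rho$ in $\log\rho$ and use Fubini. The part $\alpha^{9/8}(\rho/\rho')^\alpha$ of (17) gives $O(\alpha^{-7/8})|\rho\phi_\rho|_\kappa$. The other parts give $O(\sup\rho^\kappa|\phi|+|\rho\phi_\rho|_\kappa)$. Now apply (19).
* For the third, combine (18) and (19).

Hence $|z|_\kappa\lesssim|g|_\kappa+C_*N$. By (19), $\rho^\kappa|y|$ obeys the same bound.

*Step 4: the tangential part.* From $P_a=Y_1P-P_t$ and (12), we get $|ZP|\lesssim h(\mathcal My+g)$. Since $P=0$ at $\sigma=0$,

$$|p|\lesssim\Big|\int_0^\sigma(\rho'/\rho)^\alpha\,(\mathcal Mz+\mathcal M\phi+g+C_*N)'\,d\sigma'\Big| .$$

Use the $L^1$ norm for $z$ and $g$, and the supremum for $\phi$. This gives

$$\rho^\kappa|p|\lesssim|z|_\kappa+\alpha^{-1}\sup\rho^\kappa|\phi|+|g|_\kappa+C_*N .$$

The factor $\alpha$ in (19) cancels $\alpha^{-1}$, which completes the proof. ∎

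## 7. Nonlinear estimates

Consider a smooth family of solutions of (9) for $\lambda\in[0,\lambda_1]$, with $\zeta=0$ at $\lambda=0$. Define

$$B_k(\kappa)=\max_{j\le k}\ \sup_{a,t,\lambda}\ \rho_-^\kappa\big(|Y^j\zeta|+|ZY^j\zeta|\big),\qquad \kappa_k=\frac{\alpha}{40(2k+1)^2}.$$

**Proposition 6.** *Let $k\ge3$. Assume (4), $B_1(\alpha/8)\le1$ and $B_k(\kappa_k)\le M$. Then, with $C_*$ depending also on $M$:*

1. *$\rho_-^{\alpha/2}|Y^j\zeta|\le C_*\mathcal E_k$ for $j\le2k-1$;*
2. *$B_k(3\alpha/4)\le C_*\mathcal E_k$;*
3. *$B_{k+1}(\kappa)\le C_*$ for every $\kappa>0$.*

*The required smallness of $\alpha$ and $\delta$ does not depend on $k$ or $M$.*

*Proof.* Near each point of the curve $t=\tau(a)$ with $|t|\ge\frac34$, equation (9) is the ODE $w_t=V(w)$, so $\zeta$ vanishes identically there. At all other points of that curve the $Y_i$ are tangent to it. Hence **every $Y^j\zeta$ vanishes on $t=\tau(a)$.**

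The $Y_i$ commute with $\partial_t$. So for $j\ge1$, $f=Y^j\zeta$ solves (10) with a source $F_j$. By the chain rule, $F_j-Y^j(\lambda^4\chi R)$ is a sum of terms

$$D^lU[w^0+s\zeta](f_1,\dots,f_l)\qquad\text{or}\qquad D^lV(w^0+s\zeta)(f_1,\dots,f_l),$$

with bounded coefficients, evaluated at or averaged over $s\in[0,1]$. Each argument is either $Y^iw^0$ with $i\ge1$, or $Y^i\zeta$ with $0\le i<j$. At least one argument is of the second kind, and the orders sum to at most $j$.

Let $j\le2k+1$. Take as $f_1$ the $\zeta$-argument of highest order. The other $\zeta$-arguments then have order at most $k$. Apply Lemma 2 with $\omega=C_*\rho_-^{-j\kappa_k}$ and with $\eta\rho_-^{4j\kappa_k}$ in place of $\eta$. This gives

$$h|F_j|\le C_*\sum_{i\le j}h|Y^iR|+C_*\sum_{i<j}\Big(\eta^{1/4}\mathcal MZY^i\zeta+\eta^{-1}\rho_-^{-5j\kappa_k}\mathcal MY^i\zeta\Big). \tag{20}$$

Next, put $c_i=n_i/(n_1^2+n_2^2)$, so that

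$$Z=h\big(c_1Y_1+c_2Y_2-c_1\partial_t\big). \tag{21}$$

Apply (21) to $Y^j\zeta$, substitute the equation for the time derivative, and use Lemma 2 with small $\eta$ to absorb $ZY^j\zeta$. In any $L^2$ or $L^\infty$ norm with a moderate weight, we get

$$\|ZY^j\zeta\|\le C_*\big(\|hY^{j+1}\zeta\|+\|Y^j\zeta\|+\|hF_j\|\big), \tag{22}$$

with a maximum over words understood. This also holds for $j=0$ with $F_0=\lambda^4\chi R$, on replacing $D\mathcal U[w]$ by its average over the segment from $w^0$ to $w$.

*Proof of 1.* Let

$$N_j(\gamma)=\sup_\lambda\Big(\sum_{i\le j}\|Y^i\zeta\|_\gamma+\sum_{i<j}\|ZY^i\zeta\|_\gamma\Big).$$

The function $\partial_\lambda\zeta$ solves (10) with $F=4\lambda^3\chi R$. So Proposition 4 and integration in $\lambda$ give $N_0(\alpha/8)\le C_*\mathcal E_k$. For $j\ge1$, Proposition 4, (20) with small $\eta$, and (22) give

$$N_j(\gamma)\le C_*\big(\mathcal E_k+N_{j-1}(\gamma-5j\kappa_k)\big),$$

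provided both exponents lie in $[\alpha/8,\alpha/4]$. The losses $5j\kappa_k$ sum to at most $\alpha/8$. Hence $N_{2k+1}(\alpha/4)\le C_*\mathcal E_k$.

Now flow a unit $\sigma$-interval along $Y_1$, forward or backward within $I$, for a time $\rho_-^{\alpha/8}/C_*$. By Lemma 1(b), $\rho$ and $h$ vary by bounded factors on the resulting cell. The one-dimensional Sobolev inequality in each direction gives

$$\sup_{\rm cell}|f|^2\le C_*\rho_-^{-\alpha/8}\iint_{\rm cell}\big(|f|^2+|Zf|^2+|Y_1f|^2+|ZY_1f|^2\big)\,d\sigma dt .$$

Taking $f=Y^j\zeta$ with $j\le2k-1$ proves 1.

*Proof of 2.* Induct on $j\le k$. Use (20) with $\eta=1$, (22) in the supremum norm with weight $\rho_-^{3\alpha/4}$, and part 1.

*Proof of 3.* We show by induction on $j\le k+1$ that $B_j(\kappa)\le C_*$ for all $0<\kappa\le\alpha/2$. For $j=0$ this is (4). Suppose it holds for $j-1$. Lemmas 1–3 then give $h|F_j|\le C_*\rho_-^{-\kappa/2}$, and so $|hF_j|_\kappa\le C_*$. Since $j+1\le2k-1$, part 1 and Proposition 5 give $\rho_-^\kappa|Y^j\zeta|\le C_*$. Finally, (22) and part 1 give the same bound for $ZY^j\zeta$. ∎

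**Proposition 7.** *For $\alpha$ small and then $\delta$ small, (9) with $\lambda=1$ has a smooth solution for every $\nu\in(0,1)$. It satisfies (4), and $|Y^j\zeta|+|ZY^j\zeta|\le C_*\rho_-^{-\kappa}$ for all $j\geq0$ and $\kappa>0$.*

*Proof.* We use the continuity method in $\lambda$, with the hypotheses (4) and $B_3(\kappa_3)\le1$.

*The hypotheses improve.* Proposition 6 and Lemma 3 give $B_3(\kappa_3/2)\le C_*$ and $B_3(3\alpha/4)=o(1)$. By interpolation, $B_3(\kappa_3)=o(1)$.

Apply Proposition 5 to $f=\partial_\lambda\zeta$ with $\kappa=0$. Here $N=o(1)$ by Proposition 6(1), and $|hF|_0\lesssim\alpha^{1/4}$ by (7). Integrating in $\lambda$ gives $|\zeta|\lesssim\alpha^{1/4}$.

Now apply (21) to $\zeta$. The term $h(c_1Y_1\zeta+c_2Y_2\zeta)$ and its $Z$-derivative are $o(1)$ by Proposition 6(2). Off $\mathcal A$ we have $c_1=1$, and on $\mathcal A$ we have $\rho^{-\alpha}=o(1)$. Use Lemma 2, (7), and

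$$\partial_a(\mathcal U[w]-\mathcal U[w^0])=D\mathcal U[w]\zeta_a+\int_0^1D^2\mathcal U[w^0+s\zeta](\zeta,w^0_a)\,ds .$$

For $i=0,1$ we obtain

$$\|Z^{i+1}\zeta\|_{L^\infty}\lesssim\eta^{1/4}\|Z^{i+1}\zeta\|_{L^\infty}+\eta^{-1}\sum_{l\le i}\|Z^l\zeta\|_{L^\infty}+\alpha^{1/4}.$$

Take $\eta$ to be a small absolute constant. The left side of (4) is then $O(\alpha^{1/4})$, which is less than $\frac12\alpha^{1/8}$.

*Continuation.* Fix $\nu$, and hence $\varepsilon>0$. Since $\zeta=0$ solves the equation near times $|t|\ge\frac34$, we may round the corners of $\tau$ at $a=\pm1$ without changing (9).

Work in the Banach space of functions $\zeta$ with $\zeta,\zeta_a$ continuous on $\mathbb T\times I$. Given $\zeta$, freeze the smooth field $u_X$ and solve (9) as an ODE for each label. Near any solution this defines a smooth compact map, depending smoothly on $\lambda^4$. Its fixed points are the solutions of (9), and they are $C^\infty$.

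At a solution satisfying (4), Proposition 4 shows that the identity minus the derivative of this map is injective. By the Fredholm alternative it is invertible. So a locally unique smooth branch passes through each such solution.

The branch through $w^0$ is a smooth function of $\lambda^4$, so $B_3=0$ at $\lambda=0$. The hypotheses therefore hold initially. By the improvement above, they persist along the branch. At fixed $\varepsilon$ they bound the branch in every $C^n$. It thus has a limit point at any endpoint, and it extends through that point by local uniqueness. Hence the branch reaches $\lambda=1$.

Induction on $k$ in Proposition 6(3) gives the bounds of all orders. ∎

## 8. Proof of the theorem

Fix $\alpha$ and $\delta$ as in Proposition 7. From now on constants $C$ may depend on both. For $|t|\le\frac12$, the curves $X=X_\nu$ solve $X_t=u_X(X)$ with the mollified kernel, and $\varepsilon\to0$ as $\nu\to0$.

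*Uniform smoothness away from $t=0$.* Restrict $t$ to a compact subset of $[-\frac12,\frac12]\setminus\{0\}$. There $\rho$ and $h$ are bounded above and below uniformly in $\nu$, so (5) is a uniform chord-arc bound. For words in $Y_1,Y_2$, let

$$m_{n,j}=\max_{l\le n,\ i\le j}\sup|\partial_a^lY^iX|.$$

Proposition 7 bounds every $m_{1,j}$ uniformly in $\nu$. Suppose that for some $n\ge1$ every $m_{n,j}$ is uniformly bounded. The function $Y^j(u_X(X))$ is a sum of integrals

$$\int\nabla^lK(X\mp X')\big[Y^{j_1}X\mp (Y^{j_1}X)',\dots,Y^{j_l}X\mp (Y^{j_l}X)'\big]\,\partial_b(Y^{j_0}X)'\,db .$$

Put $b=a+s$, differentiate $n$ times in $a$, and split smoothly at $|s|\approx\eta$.

For $|s|\lesssim\eta$, apply the mean value theorem to the differences. At most one factor then carries $n+1$ derivatives, so the integrand is at most $C|s|^{-\alpha}(1+m_{n+1,j})$.

For $|s|\gtrsim\eta$, only the last factor can carry $n+1$ derivatives. One integration by parts bounds this part by a constant $C_\eta$.

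Together with (21), this gives

$$m_{n+1,j}\le C\eta^{1-\alpha}m_{n+1,j}+C_\eta .$$

Taking $\eta$ small closes the induction. Since $\partial_t=Y_1-n_1\partial_a$, all space-time derivatives of $X_\nu$ are uniformly bounded.

*The limit.* On $\mathbb T\times[-\frac12,\frac12]$ we have $|X_a|\lesssim\rho/h\le C$ and $|X_t|\lesssim\rho^{1-\alpha}\le C$. So a subsequence converges uniformly there, and in $C^\infty$ away from $t=0$. By (5), for $t\ne0$ the limit curves $\pm X$ are embedded. By dominated convergence, they solve $X_t=u_X(X)$ with the true kernel.

In the collision case, $\pm X$ are two disjoint counterclockwise Jordan curves lying in slightly enlarged opposite quadrants. They bound a solution $\mathbf 1_{\Omega(t)}$ of (1).

In the pinch-off case, they form one clockwise Jordan curve, which gives a solution $-\mathbf 1_{\Omega(t)}$. The symmetry $\theta(x)\mapsto-\theta(\bar x)$ of (1) changes its sign.

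*Rates.* In the limit $\nu=0$, $r(t)$ is comparable to $d(|t|)$. By (4) and Lemma 1(c), $\min|X|\approx r(t)$. Since $|ZX|\approx\rho$ and $|Z^2X|\lesssim\rho$, the curvature is $O(1/r(t))$. On the core, $X/r(t)$ is $O(\alpha^{1/8})$-close to $\Gamma$ in $C^2$, and the curvature of $\Gamma$ at $\xi=0$ is comparable to $1$. So the maximal curvature is comparable to $1/r(t)$.

*The singular time.* Since $r(0)\to0$ as $\nu\to0$, we have $X(0,0)=0$. For fixed $0<|a|\le3$ at $t=0$, we have $\rho^\alpha\gtrsim\alpha|a|$ and $E_0\to0$ as $\nu\to0$. By Lemma 1(c,d) and (4), $X(a,0)$ is nonzero. It lies within angle $O(\alpha^{1/8})$ of the positive real axis if $a>0$, and of the positive imaginary axis if $a<0$. So the arcs $X$ and $-X$ meet at the origin, and neither is a $C^1$ curve there. ∎
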